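\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{A linear weak type bound for the maximal operator of an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the weak type $(1,1)$ constant of the centred Hardy--Littlewood maximal operator is $O(n)$ for every norm on $\R^n$. This removes the logarithm from the $O(n\log n)$ bound proved by Stein and Str\"omberg in 1983. The main step is the construction, by a parabolic equation on Gauss space, of a nonlinear substitute for the barycentre of a measure on a convex body.
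\end{abstract}

\section{Introduction and main results}

\subsection{The problem and the main result}

Let $K\subset\R^n$ be an origin-symmetric convex body, that is, the unit ball of a norm $\|\cdot\|$. We are concerned with the operators
\[
A_rf(x)=\frac1{|rK|}\int_{rK}f(x-z)\,dz,\qquad M_Kf=\sup_{r>0}A_r|f|,
\]
and with the least constant $c(K)$ such that $\lambda|\{M_Kf>\lambda\}|\le c(K)\|f\|_1$ for all $f\in L^1$ and $\lambda>0$. On $L^p$ with $p>3/2$, the norm of $M_K$ is bounded independently of $n$ and $K$, by Bourgain~\cite{Bou} and Carbery~\cite{Car}. The problem of how $c(K)$ grows with $n$ goes back to Stein and Str\"omberg~\cite{SS}, and the following is known.

\begin{itemize}
\item[a)] For every $K$ we have $c(K)=O(n\log n)$~\cite{SS}. Naor and Tao~\cite{NT} extended this to a large class of $n$-dimensional metric measure spaces, and showed that $n\log n$ is the correct order in that class.
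\item[b)] For the Euclidean ball, comparison with the heat semigroup gives $O(n)$~\cite{SS}. This was recently improved to $O(\sqrt n\log n)$ by Spector and Stockdale~\cite{SpSt}.
\item[c)] For the cube, $c(K)\to\infty$ by Aldaz~\cite{Ald}. Rates were obtained by Aubrun~\cite{Aub} and by Iakovlev and Str\"omberg~\cite{IS}, the latter of order $n^{1/4}$.
\end{itemize}

The arguments in b) rely on rotational symmetry, while the examples in~\cite{NT} show that volume growth alone cannot improve on a). As far as we know, it has remained open whether the logarithm in a) is needed for normed spaces. We show that it is not.

\begin{thm}\label{thm-main}
There is an absolute constant $C$ such that $c(K)\le Cn$ for every $n\ge1$ and every origin-symmetric convex body $K\subset\R^n$.
\end{thm}

The proof is given in Section~\ref{sec-final}.

\begin{rmk}
No smoothness, uniform convexity or further symmetry of $K$ is assumed. We do not address lower bounds. The numerical exponents below are chosen for ease of checking; all that matters is that the dependence between the parameters is polynomial.
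\end{rmk}

\subsection{Method of proof and main analytic ingredient}

Let $Z$ be uniformly distributed on $K$. Since $c(K)$ is invariant under linear maps, we assume throughout that $\Cov Z=I$.

By~\cite{NT} it is enough to consider radii in $[1,n]$. These fill about $\log n$ dyadic scales, and each scale contains about $n$ essentially different radii. This accounts for the bound $n\log n$. We show instead that a given piece of $f$ can make full use of only boundedly many scales. The steps are as follows.

\begin{itemize}
\item[a)] Split $f$ according to the first scale at which its averages are no longer very large. Seen from a much larger scale, each piece is close, in transport distance, to a function of moderate size.
\item[b)] Deduce that, for such a piece $g$, the measure $g(x-z)\,dz$ on $K$ has small relative entropy after a slight Gaussian smoothing.
\item[c)] Write $\partial_rA_rg|_{r=1}=-\dv F$, where $F(x)$ is the first moment of this measure. Split $F$ into a field that is small in the norm $\|\cdot\|$ and a field with small divergence.
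\item[d)] Conclude that the level sets of $A_rg$ change slowly with $r$, and sum over the scales.
\end{itemize}

We say that $0\le g\in L^1$ is \emph{$\eps$-spread} if there is a measure $\pi$ on $\R^n\times\R^n$ whose first marginal has density $g$, whose second marginal has density at most $n^7$, and which satisfies
\[
\int|y-y'|^2\,d\pi(y,y')\le\eps^2n\|g\|_1 .
\]
Steps b) and c) yield the following result, proved in Section~\ref{sec-speed}.

\begin{thm}\label{thm-speed}
Let $g$ be $\eps$-spread with $\eps\ge1/n$, and set $\delta=\eps^{1/4000}$. Let $\psi:\R^n\to[0,1]$ be $n$-Lipschitz with respect to $\|\cdot\|$. Then for $1\le r\le r'\le3$,
\[
\Big|\int\psi\,(A_{r'}g-A_rg)\,dx\Big|\le Cn(r'-r)\big(\delta\|g\|_1+n^{-2}|\{\psi>0\}|\big),
\]
where $C$ is an absolute constant.
\end{thm}

The difficulty lies in step c). A measure of small relative entropy can have a barycentre of norm close to $1$: in the cube it suffices to bias one coordinate. In Section~\ref{sec-abstract} we therefore replace the barycentre by a nonlinear functional that always has small norm. Its derivative is a map into $K$ which is close to the identity when the entropy is small. Because that map takes values in $K$, convexity gives a one-sided bound on the divergence of the remaining field, and a one-sided bound is enough.

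The construction combines two familiar ideas. One is the Clark--Ocone representation of a function of a Gaussian vector. The other is the principle of Crandall and Tartar~\cite{CT} that a map preserving order and mass is an $L^1$ contraction. The geometric input, which includes the recent results of Guan~\cite{Guan} and of Klartag and Lehec~\cite{KL}, is used in Section~\ref{sec-geom}.

\paragraph{Notation}
We write $a\ll b$ if $a\le Cb$ with $C$ absolute. The symbol $|\cdot|$ denotes Euclidean length or Lebesgue measure, and $\|\cdot\|_*$ is the norm dual to $\|\cdot\|$. The standard Gaussian measure on $\R^n$ is $\gamma$, and $G$ has law $\gamma$ and is independent of the vector to which it is added. For $\varphi\ge0$ we set $\Ent(\varphi)=\int\varphi\log(\varphi/\int\varphi\,d\gamma)\,d\gamma$.

\section{General background on entropy and convex bodies}

We write $h$ for differential entropy, $J$ for Fisher information, $D(\cdot\,|\,\cdot)$ for relative entropy and $W_2$ for the Euclidean Wasserstein distance.

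Let $A$ be a symmetric convex set. Anderson's inequality~\cite{And} says that $\gamma(A+y)\le\gamma(A)$, and that the measure of $A$ under a centred Gaussian decreases as the covariance increases. By symmetry and Jensen's inequality, $\gamma(A+y)\ge e^{-|y|^2/2}\gamma(A)$. Talagrand's inequality~\cite{Tal} states that $W_2(\mu,\gamma)^2\le2D(\mu\,|\,\gamma)$. Applied to $\gamma$ conditioned on $A$, it gives
\begin{equation}\label{eq-dist}
\E\dist(G,A)^2\le2\log(1/\gamma(A)),
\end{equation}
where $\dist$ is Euclidean distance.

For a square integrable random vector $X$, the quantity $J(X+sG)$ is nonincreasing in $s$ and is at most $n/s^2$. Hence de Bruijn's identity and the HWI inequality~\cite{OV} for Lebesgue measure give, respectively,
\begin{align}
s^2J(X+sG)&\le2\big(h(X+sG)-h(X)\big),\label{eq-deB}\\
h(X'+sG)-h(X+sG)&\le s^{-1}\sqrt n\,W_2(X,X').\label{eq-HWI}
\end{align}

We also use the following five theorems.

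\begin{itemize}
\item[i)] (Pisier~\cite{Pis}.) There is a centred ellipsoid $\mathcal E$ such that, for all $t\ge1$, $K$ is covered by $e^{Cn/t}$ translates of $t\mathcal E$, and $\mathcal E$ is covered by $e^{Cn/t}$ translates of $tK$.
\item[ii)] (Klartag--Lehec~\cite{KL}.) The density of a log-concave random vector $X$ in $\R^k$ is at most $C^k(\det\Cov X)^{-1/2}$.
\item[iii)] (Guan~\cite{Guan}; see also~\cite{KL}.) The conditional covariance $\Sigma_t=\Cov(Z\mid\sqrt tZ+G)$ satisfies $\E\tr\Sigma_t^2\ll n$ for all $t>0$.
\item[iv)] (Paouris~\cite{Pao}.) For $2\le q\le\sqrt n$ we have $(\E|Z|^q)^{1/q}\ll\sqrt n$.
\item[v)] (Naor--Tao~\cite{NT}, localisation theorem, together with scaling.) If $c'$ is the weak type $(1,1)$ constant of $f\mapsto\sup_{1\le r\le n}A_r|f|$, then $c(K)\ll1+c'$.
\end{itemize}

Recall the standard identities $\frac d{dt}\E\tr\Sigma_t=-\E\tr\Sigma_t^2$ and $\frac d{dt}h(\sqrt tZ+G)=\frac12\E\tr\Sigma_t$; see~\cite{GSV,KL}. Since $\Sigma_0=I$, item iii) implies
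\begin{equation}\label{eq-Guan}
D(\sqrt tZ+G\,|\,\gamma)=\tfrac12nt-\big(h(\sqrt tZ+G)-h(G)\big)\ll nt^2.
\end{equation}

\section{Abstract setup}\label{sec-abstract}

\subsection{Main assumptions and result}

Fix $\delta\in(0,1/2]$ and put
\[
L=\delta^{-5},\qquad\kappa=\delta^{20},\qquad\eta=\delta^{246}.
\]
In this section we assume only the following.

\begin{itemize}
\item[\textbf{(H1)}] $\Psi:\R^n\to K$ is smooth, odd and $L$-Lipschitz in the Euclidean metric.
\item[\textbf{(H2)}] $\log\big(2/\gamma(\delta^{-240}K)\big)\ll\delta^{80}n$.
\end{itemize}

Let $\mathcal D$ be the set of positive measurable functions on $\R^n$ that are bounded and bounded away from zero. The functional below is our substitute for $\varphi\mapsto\int\Psi\varphi\,d\gamma$.

\begin{thm}\label{thm-bary}
Assume (H1) and (H2). There are a map $\B:\mathcal D\to\R^n$ and measurable maps $T_\varphi:\R^n\to K$, $\varphi\in\mathcal D$, with the following properties.
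\begin{itemize}
\item[i)] $\|\B(\varphi)\|\le3\delta\int\varphi\,d\gamma$.
\item[ii)] $\B$ is Lipschitz in the $L^2(\gamma)$ metric, and as $\varphi'\in\mathcal D$ tends to $\varphi$ in $L^2(\gamma)$,
\[
\B(\varphi')-\B(\varphi)=\int T_\varphi\,(\varphi'-\varphi)\,d\gamma+o\big(\|\varphi'-\varphi\|_{L^2(\gamma)}\big).
\]
\item[iii)] $\int|T_\varphi-\Psi|^2\varphi\,d\gamma\ll\delta^{10}n\int\varphi\,d\gamma+\delta^{-600}\Ent(\varphi)$.
\end{itemize}
\end{thm}

\subsection{A truncated drift}

Time runs over $[t_0,t_1]=[\kappa,1-\kappa]$. For $\zeta\in\R^n$ put
\[
\Phi_t(\zeta)=\E\,\Psi\big(\sqrt{t/t_1}\,\zeta+\sqrt{1-t/t_1}\,G\big),\qquad
\Gamma=\Gamma_t(\zeta)=\sqrt{t_1/t}\;\nabla\Phi_t(\zeta).
\]
The matrix $\Gamma$ has operator norm at most $L$. Choose $R$ so large that $\P(\eta|G|>R)\le\frac12\gamma(\delta^{-240}K)$. Let $\Pi$ be the Euclidean nearest point projection onto the symmetric convex set
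\[
Q=Q_t(\zeta)=\{p\in\R^n:\ \Gamma p\in\delta K,\ |p|\le R\},
\]
and define
\[
P(p)=(1-\kappa)P_0(p),\qquad P_0(p)=\E\,\Pi(p+\eta G).
\]
These maps are smooth in $p$ and measurable in $(t,\zeta)$. We suppress the dependence on $(t,\zeta)$.

\begin{lemma}\label{lem-P}
We have $P(0)=0$ and $\Gamma P(p)\in\delta K$. The matrix $\nabla P$ is symmetric, with $0\le\nabla P\le(1-\kappa)I$. The vectors $P(p)$ and $\nabla P(p)p$ are bounded uniformly in $t,\zeta,p$. Finally,
\begin{equation}\label{eq-HS}
\|I-\nabla P(p)\|_{HS}^2\ll\delta^{40}n+\eta^{-1}\sqrt n\,|p|.
\end{equation}
\end{lemma}

\begin{proof}
The map $\Pi$ is odd, takes values in $Q$, and is the $1$-Lipschitz gradient of a convex function. This gives the first two sentences and $|P|\le R$. Since $\Pi$ is constant on the ray from $\Pi y$ through $y$, we have $\nabla\Pi(y)(y-\Pi y)=0$ almost everywhere. With $y=p+\eta G$ this gives
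\[
|\nabla P_0(p)p|=\big|\E\,\nabla\Pi(y)(\Pi y-\eta G)\big|\le R+\eta\sqrt n.
\]

By Anderson's inequality, $\P(\eta\Gamma G\in\delta K)\ge\P(\eta LG\in\delta K)=\gamma(\delta^{-240}K)$. Thus $\P(\eta G\in Q)\ge\frac12\gamma(\delta^{-240}K)$, and \eqref{eq-dist} and (H2) give $\E\dist(\eta G,Q)^2\ll\eta^2\delta^{80}n$. Gaussian integration by parts now yields
\[
\tr(I-\nabla P_0(p))=\eta^{-1}\E\langle y-\Pi y,G\rangle
\le\eta^{-1}\sqrt n\,\big(\E\dist(y,Q)^2\big)^{1/2}\ll\eta^{-1}\sqrt n\,|p|+\delta^{40}n.
\]
The eigenvalues of $\nabla P_0$ lie in $[0,1]$, so $\|I-\nabla P\|_{HS}^2\le2\kappa^2n+2\tr(I-\nabla P_0)$. This proves \eqref{eq-HS}.
\end{proof}

\subsection{The evolution equation}

We work with functions of $(\zeta,\xi)\in\R^n\times\R^n$. For the rest of this section, integrals with no measure indicated are taken with respect to $\gamma\otimes\gamma$. Let $V=H^1(\gamma\otimes\gamma)$, and let $\mathcal W$ be the space of $\rho\in L^2([t_0,t_1];V)$ with $\partial_t\rho\in L^2([t_0,t_1];V^*)$. We use the usual chain rule for truncations and smooth functions of bounded elements of $\mathcal W$, which follows by mollifying in time.

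Put
\[
\alpha=(2t)^{-1/2},\qquad\beta=(2(1-t))^{-1/2},\qquad N(\rho,q)=|\rho|\,P(q/|\rho|),
\]
with $N(0,q)=0$. By Lemma~\ref{lem-P}, $N$ is Lipschitz in $\rho$, is $(1-\kappa)$-Lipschitz in $q$, vanishes for $q=0$, and is $C^1$ on $\{\rho>0\}$. Define
\begin{equation}\label{eq-form}
a_t(\rho,v)=\int\Big(\alpha^2\nabla_\zeta\rho\cdot\nabla_\zeta v+\beta^2\nabla_\xi\rho\cdot\nabla_\xi v-2\alpha\beta\,N(\rho,\nabla_\xi\rho)\cdot\nabla_\zeta v\Big).
\end{equation}
Given $\varphi\in\mathcal D$, consider the problem
\begin{equation}\label{eq-pde}
\langle\partial_t\rho,v\rangle=-a_t(\rho,v)\quad(v\in V),\qquad\rho_{t_0}(\zeta,\xi)=\varphi(\xi).
\end{equation}
If $P$ were the identity, this equation would essentially transfer the density $\varphi$ from the variable $\xi$ to the variable $\zeta$. The truncation limits the drift that $\zeta$ receives on the way.

Since $N$ is $(1-\kappa)$-Lipschitz in $q$, we have
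\[
a_t(\rho,\rho-\rho')-a_t(\rho',\rho-\rho')\ge c_1\|\rho-\rho'\|_V^2-c_2\|\rho-\rho'\|_{L^2}^2,
\]
with $c_1,c_2>0$ independent of $t,\rho,\rho'$. The operator associated with $a_t$ is also Lipschitz from $V$ to $V^*$. By the existence theorem for monotone parabolic equations~\cite[Chapter~2]{Lions}, applied to $e^{-c_2t}\rho$, problem \eqref{eq-pde} has a unique solution $\rho\in\mathcal W$. By Gronwall's lemma, $\varphi\mapsto\rho$ is Lipschitz from $L^2(\gamma)$ to $L^2([t_0,t_1];V)\cap C([t_0,t_1];L^2)$. These qualitative constants play no role in our estimates. We define
\[
\B(\varphi)=\int\Psi(\zeta)\,\rho_{t_1}.
\]

\begin{lemma}\label{lem-rho}
We have $\inf\varphi\le\rho\le\sup\varphi$ and $\int\rho_t=\int\varphi\,d\gamma$. The function $t\mapsto\int\rho_t\log\rho_t$ is nonincreasing, and $p=\nabla_\xi\log\rho$ satisfies
\begin{equation}\label{eq-diss}
\int_{t_0}^{t_1}\beta^2\int\rho|p|^2\,dt\le\kappa^{-1}\Ent(\varphi).
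\end{equation}
Moreover, $\|\B(\varphi)\|\le3\delta\int\varphi\,d\gamma$.
\end{lemma}

\begin{proof}
Since $|N(\rho,q)|\le|q|$, testing with $(\rho-\sup\varphi)_+$ and $(\inf\varphi-\rho)_+$ gives the pointwise bounds. Testing with $1$ gives conservation of mass. Testing with $\log\rho$ gives
\[
\frac d{dt}\int\rho\log\rho=-\int\rho\Big(\big|\alpha\nabla_\zeta\log\rho-\beta P(p)\big|^2+\beta^2\big(|p|^2-|P(p)|^2\big)\Big)\le-\kappa\beta^2\int\rho|p|^2,
\]
and \eqref{eq-diss} follows.

By Mehler's formula, $\partial_t\Phi+\alpha^2(\Delta_\zeta-\zeta\cdot\nabla_\zeta)\Phi=0$. Hence
\[
\frac d{dt}\int\Phi_t\rho_t=2\alpha\beta\sqrt{t/t_1}\int\rho\,\Gamma P(p)=\frac1{\sqrt{t_1(1-t)}}\int\rho\,\Gamma P(p).
\]
We have $\int\Phi_{t_0}\rho_{t_0}=0$, because $\Phi_{t_0}$ is odd and $\rho_{t_0}$ does not depend on $\zeta$. Also $\Phi_{t_1}=\Psi$ and $\Gamma P(p)\in\delta K$. Integration in $t$ gives the last assertion.
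\end{proof}

\subsection{The linearised equation}

Fix $\varphi$ and its solution $\rho$. Put $H=\nabla P(p)$ and $b=P(p)-Hp$. These are the partial derivatives of $N$ at $(\rho,\nabla_\xi\rho)$, and both are bounded. Let $a_t'(d,v)$ be the bilinear form obtained from $a_t(d,v)$ on replacing $N(d,\nabla_\xi d)$ by $H\nabla_\xi d+bd$. It satisfies the same coercivity inequality as above, and
\begin{equation}\label{eq-Euler}
a_t'(\rho,v)=a_t(\rho,v).
\end{equation}
Let $\Theta$, with components in $\mathcal W$, solve the backward linear problem
\begin{equation}\label{eq-dual}
\langle\partial_t\Theta,v\rangle=a_t'(v,\Theta)\quad(v\in V),\qquad\Theta_{t_1}(\zeta,\xi)=\Psi(\zeta).
\end{equation}
We define $T_\varphi(\xi)=\int\Theta_{t_0}(\zeta,\xi)\,d\gamma(\zeta)$.

\begin{lemma}\label{lem-dual}
The maps $\Theta$ and $T_\varphi$ take values in $K$, and Theorem~\ref{thm-bary} ii) holds.
\end{lemma}

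\begin{proof}
Let $\|\nu\|_*=1$. Constants satisfy the equation in \eqref{eq-dual}, and hence so does $y=\langle\nu,\Theta\rangle-1$. Testing with $y_+$ gives
\[
-\frac12\frac d{dt}\int y_+^2=-a_t'(y_+,y_+)\le c_2\int y_+^2.
\]
Since $y_+=0$ at time $t_1$, it vanishes identically. Letting $\nu$ range over a countable dense set gives $\Theta\in K$ almost everywhere. By convexity, $T_\varphi\in K$.

We have already seen that $\B$ is Lipschitz. Let $\rho'$ be the solution with datum $\varphi'$, and put $d=\rho'-\rho$. Then
\[
N(\rho',\nabla_\xi\rho')-N(\rho,\nabla_\xi\rho)=H'\nabla_\xi d+b'd,
\]
where $H',b'$ are the averages of the partial derivatives of $N$ along the segment joining the two arguments. They are uniformly bounded, and they converge in measure to $H,b$ as $\varphi'\to\varphi$. Pairing the equations for $d$ and $\Theta$ gives
\[
\B(\varphi')-\B(\varphi)-\int T_\varphi(\varphi'-\varphi)\,d\gamma
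=\int_{t_0}^{t_1}2\alpha\beta\int\nabla_\zeta\Theta\,\big((H'-H)\nabla_\xi d+(b'-b)d\big)\,dt.
\]
By dominated convergence, $\nabla_\zeta\Theta\,(H'-H)$ and $\nabla_\zeta\Theta\,(b'-b)$ tend to zero in space-time $L^2$. The norm of $d$ in $L^2([t_0,t_1];V)$ is $O(\|\varphi'-\varphi\|_{L^2(\gamma)})$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-bary}}

Only iii) remains. Multiplying $\varphi$ by a positive constant does not change $p$ or $\Theta$, so we assume $\int\varphi\,d\gamma=1$ and write $E=\Ent(\varphi)$.

Let $a_t^0$ be the form \eqref{eq-form} with $N(\rho,q)$ replaced by $q$, and set
\[
U_t(\zeta,\xi)=\Psi\big(\sqrt t\,\zeta+\sqrt{1-t}\,\xi\big).
\]
Since $\alpha\sqrt t=\beta\sqrt{1-t}=1/\sqrt2$, direct differentiation gives
\[
(\alpha\nabla_\zeta-\beta\nabla_\xi)U=0,\qquad
\partial_tU+(2\alpha\beta\xi-\alpha^2\zeta)\cdot\nabla_\zeta U-\beta^2\xi\cdot\nabla_\xi U=0.
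\]
After Gaussian integration by parts, these identities show that $\langle\partial_tU,v\rangle=a_t^0(v,U)$ for $v\in V$.

Put $w=\Theta-U$, which is bounded. By \eqref{eq-pde}, \eqref{eq-Euler} and \eqref{eq-dual},
\[
\frac d{dt}\int\rho|w|^2=\sum_i\big(2a_t'(\rho w_i,w_i)-a_t'(\rho,w_i^2)\big)+2\sum_i(a_t'-a_t^0)(\rho w_i,U_i)=:S_1+S_2.
\]
Note that $H\nabla_\xi(\rho w_i)+b\rho w_i=\rho(H\nabla_\xi w_i+P(p)w_i)$. Therefore
\begin{align*}
S_1&=2\sum_i\int\rho\big(\alpha^2|\nabla_\zeta w_i|^2+\beta^2|\nabla_\xi w_i|^2-2\alpha\beta H\nabla_\xi w_i\cdot\nabla_\zeta w_i\big)
\ge2\kappa\beta^2\int\rho\|\nabla_\xi w\|_{HS}^2,\\
S_2&=4\alpha\beta\sum_i\int\rho\big((I-H)\nabla_\xi w_i+(p-P(p))w_i\big)\cdot\nabla_\zeta U_i.
\end{align*}
The operator norm of $\alpha\nabla_\zeta U$ is at most $L/\sqrt2$, and $|p-P(p)|\le|p|$. Thus
\[
|S_2|\le2\sqrt2\,L\beta\int\rho\big(\|I-H\|_{HS}\|\nabla_\xi w\|_{HS}+|p||w|\big).
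\]
By Young's inequality,
\begin{equation}\label{eq-energy}
-\frac d{dt}\int\rho|w|^2\le\int\rho|w|^2+\frac{L^2}\kappa\int\rho\|I-H\|_{HS}^2+2L^2\beta^2\int\rho|p|^2.
\end{equation}

Both $|w_{t_1}|$ and $|U_{t_0}-\Psi(\xi)|$ are at most $L\sqrt\kappa(|\zeta|+|\xi|)$. The entropy inequality, with the function $(|\zeta|^2+|\xi|^2)/4$, and Lemma~\ref{lem-rho} give $\int\rho_t(|\zeta|^2+|\xi|^2)\ll n+E$. Since $\beta^2\ge1/2$, estimate \eqref{eq-diss} gives $\int_{t_0}^{t_1}\int\rho|p|\,dt\le\sqrt{2E/\kappa}$.

We now apply Gronwall's lemma to \eqref{eq-energy}, and use \eqref{eq-HS}, \eqref{eq-diss} and Jensen's inequality in $\zeta$. This gives
\begin{align*}
\int|T_\varphi-\Psi|^2\varphi\,d\gamma
&\ll L^2\Big(\kappa(n+E)+\frac{\delta^{40}n}\kappa+\frac{\sqrt{nE}}{\eta\kappa^{3/2}}+\frac E\kappa\Big)\\
&\ll\delta^{-10}\big(\delta^{20}n+\delta^{-276}\sqrt{nE}+\delta^{-20}E\big).
\end{align*}
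Finally, $\delta^{-276}\sqrt{nE}\le\delta^{20}n+\delta^{-572}E$, and iii) follows.\qed

\section{On Gaussian approximation of $K$, and verification of (H1)--(H2)}\label{sec-geom}

\begin{lemma}\label{lem-ball}
For $4\le t\le n^3$ we have $\log(2/\gamma(tK))\ll nt^{-1/3}$. In particular, (H2) holds whenever $\delta^{-240}\le n^3$.
\end{lemma}

\begin{proof}
For this proof only, use coordinates in which Pisier's ellipsoid $\mathcal E$ is the Euclidean ball of radius $\sqrt n$ and $\Sigma=\Cov Z$ is diagonal, with entries $\sigma_1^2\ge\dots\ge\sigma_n^2$. We must bound from below the measure of $tK$ under $\gamma_\Sigma=\mathcal N(0,\Sigma)$.

Cover $K$ by $e^{Ck}$ translates of $(n/k)\mathcal E$. The projection of $K$ on the first $k$ coordinates then has volume at most $(C(n/k)^{3/2})^k$. The projection of $Z$ is log-concave, so its density is at most $(C/\sigma_k)^k$ by the Klartag--Lehec theorem. Hence $\sigma_k\ll(n/k)^{3/2}$, and so
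\[
\sum_k\log_+(\sigma_k/\sqrt t)\ll nt^{-1/3}.
\]
Let $\Sigma'$ be diagonal with entries $\min(\sigma_k^2,t)$. Comparing densities and then using Anderson's inequality, we get
\[
\gamma_\Sigma(tK)\ge e^{-Cnt^{-1/3}}\gamma_{\Sigma'}(tK)\ge e^{-Cnt^{-1/3}}\gamma_I(\sqrt tK).
\]
The ball $2\mathcal E$ has $\gamma_I$-measure at least $3/4$ and is covered by $e^{Cn/\sqrt t}$ translates of $\sqrt tK$. By Anderson's inequality again, $\gamma_I(\sqrt tK)\ge\frac34e^{-Cn/\sqrt t}$. Since $nt^{-1/3}\ge1$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-ent}
For $n^{-4}\le s\le1/16$ we have $h(Z+sG)-\log|K|\ll ns^{1/4}$.
\end{lemma}

\begin{proof}
Put $t=s^{-3/4}$ and $K'=(1+2st)K$. Consider the probability density $q(x)=\gamma\{y:x-sy\in K'\}/|K'|$. At $x=Z+sG$ the set in braces contains $G+2tK$. This in turn contains a translate of $tK$ by a vector of length $\dist(G,tK)$. Therefore
\[
q(Z+sG)\ge|K'|^{-1}\gamma(tK)\,e^{-\dist(G,tK)^2/2}.
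\]
By Gibbs' inequality and \eqref{eq-dist},
\[
h(Z+sG)\le-\E\log q(Z+sG)\le\log|K|+2stn+2\log(1/\gamma(tK)).
\]
Now apply Lemma~\ref{lem-ball}.
\end{proof}

The next lemma uses the heat flow transport map of Kim and Milman~\cite{KM}.

\begin{lemma}\label{lem-Psi}
Let $1/n\le\delta\le1/2$ and $s=\delta^4$. Put $X=Z+sG$ and $m(x)=\E(Z\mid X=x)$. Then $0\le\nabla m\le I$ and
\begin{equation}\label{eq-trace}
\E\big(n-\tr\nabla m(X)\big)\ll\delta n.
\end{equation}
Moreover, there are a map $\Psi$ satisfying (H1) and a random vector $\Xi$ of law $\gamma$, conditionally independent of $Z$ given $X$, such that
\begin{equation}\label{eq-couple}
\E|m(X)-\Psi(\Xi)|^2\ll\delta^{10}n.
\end{equation}
\end{lemma}

\begin{proof}
Let $q_v$ be the density of $Z+\sqrt vG$. It is smooth, even and log-concave, and $-v^{-1}I\le\nabla^2\log q_v\le0$. We have $m(x)=x+s^2\nabla\log q_{s^2}(x)$. Hence $0\le\nabla m\le I$, and the left side of \eqref{eq-trace} equals $s^2J(X)$. So \eqref{eq-trace} follows from \eqref{eq-deB} and Lemma~\ref{lem-ent}.

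The flow of $dx/dv=-\frac12\nabla\log q_v(x)$ from $v=s^2$ to $v=L^2$ carries $q_{s^2}$ to $q_{L^2}$. The vector field is odd and globally Lipschitz, with positive semidefinite derivative. Thus the inverse $S$ of the flow map is smooth, odd and $1$-Lipschitz. Since $m$ is odd and takes values in $K$, the map $\Psi(\xi)=m(S(L\xi))$ satisfies (H1).

The vector $X'=S^{-1}(X)$ has the law of $Z+LG$. By Talagrand's inequality and \eqref{eq-Guan}, it can be coupled with a standard Gaussian $\Xi$ so that
\[
\E|X'-L\Xi|^2\le2L^2D(Z/L+G\,|\,\gamma)\ll n/L^2.
\]
We sample $\Xi$ from its conditional law given $X'$, using no further information about $Z$. Since $|m(X)-\Psi(\Xi)|\le|X'-L\Xi|$, we obtain \eqref{eq-couple}.
\end{proof}

\section{Proof of Theorem~\ref{thm-speed}}\label{sec-speed}

We always have $\|A_{r'}g-A_rg\|_1\le2n(r'-r)\|g\|_1$, so we may assume $\delta\le1/2$. Since $\delta\ge n^{-1/4000}$, the results of Section~\ref{sec-geom} apply. We take $s,X,m,\Psi,\Xi$ from Lemma~\ref{lem-Psi}, and $\B,T_\varphi$ from Theorem~\ref{thm-bary}.

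Convolving $g$ with a Gaussian preserves the property of being $\eps$-spread, as does replacing $g$ by $g(r\,\cdot)$ with $r\ge1$. By approximation in $L^1$, we may therefore assume that $g$ is a Gaussian convolution. In particular it is smooth and positive, and it vanishes at infinity. Put
\[
u(x)=A_1g(x)=\E\,g(x-Z),\qquad F(x)=\E\big(Z\,g(x-Z)\big).
\]
Then $\partial_rA_rg|_{r=1}=-\dv F$ and $\|F\|\le u$. By scaling and integration in $r$, it suffices to show that
\begin{equation}\label{eq-goal}
\Big|\int\psi\dv F\,dx\Big|\ll n\big(\delta\|g\|_1+n^{-2}|\{\psi>0\}|\big)
\end{equation}
whenever $0\le\psi\le1$ and $\|\nabla\psi\|_*\le3n$.

Define
\[
\varphi_x(\xi)=\E\big(g(x-Z)\mid\Xi=\xi\big),\qquad F_0(x)=\B(\varphi_x).
\]
Here $\varphi_x\in\mathcal D$ and $\int\varphi_x\,d\gamma=u(x)$, and $x\mapsto\varphi_x$ is $C^1$ with values in $L^2(\gamma)$. Hence $F_0$ is differentiable and locally Lipschitz, and
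\begin{equation}\label{eq-F0}
\|F_0\|\le3\delta u.
\end{equation}

\subsection{Entropy estimates}

Let $\Omega=\{u\ge n^{-2}e^{-1/\delta}\}$, which is compact.

\begin{lemma}\label{lem-post}
We have $\int_\Omega\Ent(\varphi_x)\,dx\ll\delta^{800}n\|g\|_1$.
\end{lemma}

\begin{proof}
Let $\pi$ be as in the definition of $\eps$-spread. Given $x$, let $(Y,Y')$ have law $1_K(x-y)\,d\pi(y,y')/(u(x)|K|)$, and put $d(x)^2=\E|Y-Y'|^2$. Then $\int ud^2\,dx\le\eps^2n\|g\|_1$, and so $\int ud\,dx\le\eps\sqrt n\|g\|_1$.

The vector $Z_x=x-Y$ has density $g(x-z)/u(x)$ with respect to the law of $Z$. The vector $Y'$ has Lebesgue density at most $n^7/(u(x)|K|)$. Put $\sigma=\eps^{4/5}$, so that $1/n\le\sigma\le s$. Adding independent noise increases entropy, so \eqref{eq-HWI} gives
\[
h(Z_x+\sigma G)\ge\log|K|-\log(n^7/u(x))-\sigma^{-1}\sqrt n\,d(x).
\]

Write the density of $Z+\sigma G$ as $e^{-\ell}/|K|$. Then $\ell\ge0$, and Lemma~\ref{lem-ent} gives $\E\ell(Z+\sigma G)\ll n\sigma^{1/4}$. Since $\sigma\le s$, the Markov kernel from $Z$ to $\Xi$ factors through $Z+\sigma G$. By the data processing inequality,
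\[
\frac{\Ent(\varphi_x)}{u(x)}\le D(Z_x+\sigma G\,|\,Z+\sigma G)\le\log\frac{n^7}{u(x)}+\frac{\sqrt n\,d(x)}\sigma+\E\ell(Z_x+\sigma G).
\]
By Fubini's theorem, $\int u(x)\E\ell(Z_x+\sigma G)\,dx=\|g\|_1\E\ell(Z+\sigma G)$. Therefore
\[
\int_\Omega\Ent(\varphi_x)\,dx\ll\big(\log n+\delta^{-1}+n\eps/\sigma+n\sigma^{1/4}\big)\|g\|_1\ll n\eps^{1/5}\|g\|_1,
\]
where we used $\eps\ge1/n$. Since $\eps^{1/5}=\delta^{800}$, this is the claim.
\end{proof}

\subsection{A one-sided bound on the divergence}

\begin{lemma}\label{lem-div}
We have $\int_\Omega\big(\dv(F-F_0)\big)_+\,dx\ll\delta n\|g\|_1$.
\end{lemma}

\begin{proof}
Fix $x$ and write $T=T_{\varphi_x}$. Put $\tau(y)=\E(T(\Xi)\mid X=y)$ and
\[
v(z)=z-\E\,\tau(z+sG).
\]
The field $v$ is smooth, and $z-v(z)\in K$ because $T$ takes values in $K$. Let $\nu$ be the outer unit normal of $K$. By convexity, $\langle v(z),\nu(z)\rangle\ge0$ almost everywhere on $\partial K$.

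Theorem~\ref{thm-bary} ii) gives $\dv F_0(x)=\E\langle T(\Xi),\nabla g(x-Z)\rangle$. Conditioning on $Z$ and applying the divergence theorem, we obtain
\begin{align*}
\dv(F-F_0)(x)&=\E\langle v(Z),\nabla g(x-Z)\rangle\\
&=\E\big(g(x-Z)\dv v(Z)\big)-\frac1{|K|}\int_{\partial K}g(x-z)\langle v,\nu\rangle\,dS\\
&\le\E\big(g(x-Z)\dv v(Z)\big).
\end{align*}
Gaussian integration by parts gives
\[
\dv v(z)=\E\big(n-\tr\nabla m(z+sG)\big)-s^{-1}\E\langle(\tau-m)(z+sG),G\rangle.
\]
Consequently $\dv(F-F_0)(x)\le I_1(x)+I_2(x)$, where
\begin{align*}
I_1(x)&=\E\Big(g(x-Z)\big(n-\tr\nabla m(X)+s^{-1}|\Psi(\Xi)-m(X)||G|\big)\Big),\\
I_2(x)&=s^{-1}\E\big(g(x-Z)\,|T(\Xi)-\Psi(\Xi)||G|\big).
\end{align*}
Both terms are nonnegative. Since $s=\delta^4$, estimates \eqref{eq-trace} and \eqref{eq-couple} give $\int I_1\,dx\ll\delta n\|g\|_1$.

For $I_2$, note that $\E(g(x-Z)|G|^2)=nu(x)$. By the Cauchy--Schwarz inequality and Theorem~\ref{thm-bary} iii),
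\begin{align*}
I_2(x)&\le\delta^{-4}\Big(nu(x)\int|T-\Psi|^2\varphi_x\,d\gamma\Big)^{1/2}\\
&\le\delta nu(x)+\delta^{-9}\int|T-\Psi|^2\varphi_x\,d\gamma
\ll\delta nu(x)+\delta^{-609}\Ent(\varphi_x).
\end{align*}
Integrate over $\Omega$ and apply Lemma~\ref{lem-post}.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm-speed}}

Let $\chi(t)$ equal $0$ for $t\le n^{-2}e^{-1/\delta}$, equal $1$ for $t\ge n^{-2}$, and be affine in $\log t$ in between. Then $0\le t\chi'(t)\le\delta$. The field
\[
F_1=\chi(u)(F-F_0)
\]
is Lipschitz and supported in $\Omega$. Since $\|F-F_0\|\le3u$, almost everywhere we have
\[
(\dv F_1)_+\le1_\Omega\big(\dv(F-F_0)\big)_++3\delta\|\nabla u\|_*.
\]
On $\partial K$ we have $\|\nu(z)\|_*=\langle z,\nu(z)\rangle$, and so
\[
\int\|\nabla u\|_*\,dx\le\frac{\|g\|_1}{|K|}\int_{\partial K}\langle z,\nu\rangle\,dS=n\|g\|_1.
\]
The integral of $\dv F_1$ vanishes. Lemma~\ref{lem-div} therefore gives
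\[
\int|\dv F_1|\,dx=2\int(\dv F_1)_+\,dx\ll\delta n\|g\|_1.
\]
On the other hand, \eqref{eq-F0} gives
\[
\|F-F_1\|\le(1-\chi(u))u+3\delta u\le n^{-2}+3\delta u.
\]
Finally,
\[
\int\psi\dv F\,dx=\int\psi\dv F_1\,dx-\int_{\{\psi>0\}}\langle\nabla\psi,F-F_1\rangle\,dx,
\]
and the last two estimates yield \eqref{eq-goal}.\qed

\section{Proof of Theorem~\ref{thm-main}}\label{sec-final}

Put $r_k=(1+1/n)^k$. Inclusion of balls shows that, for $g\ge0$ and $k\ge0$,
\begin{equation}\label{eq-Har}
A_{r_k}g(x)\le e\,A_{r_{k+1}}g(x')\quad\text{if }\|x-x'\|\le1/n.
\end{equation}
Similarly, $A_rg\le eA_{r_{k+1}}g$ for $r_k\le r\le r_{k+1}$. We first treat a single dyadic scale.

\begin{lemma}\label{lem-scale}
Let $g$ be $\eps$-spread with $\eps\ge1/n$, and let $\lambda\ge1/n$. Then
\[
\lambda\,\Big|\Big\{\sup_{1\le r\le2}A_rg>\lambda\Big\}\Big|\ll n\,\eps^{1/12000}\|g\|_1.
\]
\end{lemma}

\begin{proof}
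Write $u_k=A_{r_k}g$ and $\mu=\lambda/e$. The set in question is contained in $\bigcup_{k\le n}\{u_k>\mu\}$. If $\eps\ge1$, Chebyshev's inequality suffices. Otherwise put $\delta=\eps^{1/4000}$ and $q=\lceil\delta^{-2/3}\rceil$. Divide $\{0,\dots,n\}$ into $O(n/q)$ blocks of at most $q$ consecutive integers.

Consider a block with first element $l$. The set $B=\{u_{l+1}>\mu/\sqrt q\}$ satisfies $\mu|B|\le\sqrt q\|g\|_1$. For $k$ in the block, put $B_k=\{u_k>\mu\}\setminus B$. If $B_k$ is nonempty, let
\[
\psi(x)=\Big(1-n\inf_{x'\in B_k}\|x-x'\|\Big)_+.
\]
By \eqref{eq-Har}, on $\{\psi>0\}$ we have both $u_{k+1}>\mu/e$ and $u_l\le e\mu/\sqrt q$. The first inequality gives $|\{\psi>0\}|\le e\|g\|_1/\mu$. The second then gives $\int\psi u_l\,dx\ll q^{-1/2}\|g\|_1$.

We have $r_k-r_l\ll q/n$ and $n^{-2}/\mu\ll\delta$. Theorem~\ref{thm-speed} therefore yields
\[
\mu|B_k|\le\int\psi u_k\,dx\ll(q^{-1/2}+q\delta)\|g\|_1\ll q^{-1/2}\|g\|_1.
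\]
So each block contributes measure $O(\sqrt q\,\|g\|_1/\mu)$. Summing over the blocks gives $O(nq^{-1/2}\|g\|_1/\mu)$, and $q^{-1/2}\le\delta^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By the Vitali covering lemma we may assume that $n$ is large. Let $k_*$ be the least integer with $r_{k_*}\ge n$, so that $r_{k_*}\le2n$ and $k_*+1\le n^2$. Indices $k$ below range over $0,\dots,k_*$. By the localisation theorem of Naor and Tao and homogeneity, it suffices to prove that
\begin{equation}\label{eq-last}
\big|\{\max_kA_{r_k}f>1\}\big|\ll n\|f\|_1\qquad\text{for }0\le f\in L^1.
\end{equation}

Let $D_k=\{A_{r_k}f\le n^2\}$. By Chebyshev's inequality, the complements of these sets have total measure at most $\|f\|_1$. Define
\[
k(y)=\min\{k:\ \P(y+r_kZ\in D_k)\ge n^{-2}\},
\]
with $k(y)=\infty$ if there is no such $k$. For each $k$,
\[
\int_{D_k}A_{r_k}\big(f1_{\{k(\cdot)>k\}}\big)\,dx\le n^{-2}\|f\|_1.
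\]
Hence, outside a set of measure at most $3\|f\|_1$, we have $A_{r_k}(f1_{\{k(\cdot)>k\}})\le1/2$ for every $k$.

For $i\ge0$, let $f_i$ be the restriction of $f$ to $\{y:k(y)<\infty,\ 2^i\le r_{k(y)}<2^{i+1}\}$. Move the mass of $f_i$ at $y$ to the random point $y+r_{k(y)}Z$, conditioned to lie in $D_{k(y)}$. The resulting density is at most
\[
\sum_kn^2\,1_{D_k}A_{r_k}f\le n^6.
\]
For any event $\mathcal A$ of probability at least $n^{-2}$, H\"older's inequality and Paouris' theorem with $q=\sqrt n$ give $\E(|Z|^2\mid\mathcal A)\ll n^{4/\sqrt n}\,n\ll n$. So the quadratic cost of this transport is $O(4^in\|f_i\|_1)$. It follows that there is an absolute constant $C_1\ge2$ such that $f_i(2^j\,\cdot)$ is $C_12^{i-j}$-spread. If $2^j\le2n$, this parameter is at least $1/n$.

Suppose that $x$ lies outside the exceptional set and that $A_{r_k}f(x)>1$. Choose $j$ with $2^j\le r_k<2^{j+1}$. Then $\sum_{i\le j}A_{r_k}f_i(x)>1/2$. So for some $i\le j$,
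\[
\sup_{2^j\le r\le2^{j+1}}A_rf_i(x)>\frac1{4(j-i+1)^2}.
\]
The right side is at least $1/n$, because $2^j\le2n$ and $n$ is large. We apply Lemma~\ref{lem-scale} to $f_i(2^j\,\cdot)$ and sum over $i$ and $l=j-i$. This gives
\[
\big|\{\max_kA_{r_k}f>1\}\big|\ll\|f\|_1+n\sum_{i\ge0}\|f_i\|_1\sum_{l\ge0}(l+1)^22^{-l/12000}\ll n\|f\|_1,
\]
which is \eqref{eq-last}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ald} J.~M. Aldaz. The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension. \emph{Ann. of Math.} 173 (2011).

\bibitem{And} T.~W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} 6 (1955).

\bibitem{Aub} G. Aubrun. Maximal inequality for high-dimensional cubes. \emph{Confluentes Math.} 1 (2009).

\bibitem{Bou} J. Bourgain. On the $L^p$-bounds for maximal functions associated to convex bodies in $\R^n$. \emph{Israel J. Math.} 54 (1986).

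\bibitem{Car} A. Carbery. An almost-orthogonality principle with applications to maximal functions associated to convex bodies. \emph{Bull. Amer. Math. Soc.} 14 (1986).

\bibitem{CT} M.~G. Crandall and L. Tartar. Some relations between nonexpansive and order preserving mappings. \emph{Proc. Amer. Math. Soc.} 78 (1980).

\bibitem{Guan} Q. Guan. A note on Bourgain's slicing problem. arXiv:2412.09075.

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51 (2005).

\bibitem{IS} A.~S. Iakovlev and J.-O. Str\"omberg. Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions. \emph{Math. Res. Lett.} 20 (2013).

\bibitem{KM} Y.-H. Kim and E. Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.} 354 (2012).

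\bibitem{KL} B. Klartag and J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.} 35 (2025).

\bibitem{Lions} J.-L. Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires.} Dunod, 1969.

\bibitem{NT} A. Naor and T. Tao. Random martingales and localization of maximal inequalities. \emph{J. Funct. Anal.} 259 (2010).

\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173 (2000).

\bibitem{Pao} G. Paouris. Concentration of mass on convex bodies. \emph{Geom. Funct. Anal.} 16 (2006).

\bibitem{Pis} G. Pisier. A new approach to several results of V. Milman. \emph{J. Reine Angew. Math.} 393 (1989).

\bibitem{SpSt} D. Spector and C.~B. Stockdale. The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$. arXiv:2609.05377.

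\bibitem{SS} E.~M. Stein and J.-O. Str\"omberg. Behavior of maximal functions in $\R^n$ for large $n$. \emph{Ark. Mat.} 21 (1983).

\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).

\end{thebibliography}
\end{document}
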